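\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\LL}{\mathbb L}
\newcommand{\fl}{\mathfrak l}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}\newcommand{\Si}{\Sigma}
\newcommand{\ab}{{\rm ab}}\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
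\DeclareMathOperator{\lf}{in}\DeclareMathOperator{\coker}{coker}
\newcommand{\Section}[2]{\bigskip\par{\large #1\,. \ {\sc #2}}\par\nopagebreak}
\newenvironment{stmt}[1]{\begin{description}\item[{\sc #1.}]\em}{\end{description}}
\newcommand{\proof}{{\sc Proof.}\ }\newcommand{\qed}{\hfill$\Box$}

\begin{document}
\title{On the main conjecture of noncommutative Iwasawa theory\\ over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We prove the main conjecture of noncommutative Iwasawa theory for the following data:
\begin{itemize}
\item[] an odd prime $l$ which splits, $l=\fl\bar\fl$, in an imaginary quadratic field $F$; any finite extension $k/F$; and a Galois extension $K/k$ whose group $G=G(K/k)$ is a compact $l$-adic Lie group;
\item[] a finite set $S$ of finite primes of $k$ containing those above $l$ and those ramified in $K$. The primes of $S$ not above $\fl$ form $S'$.
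\end{itemize}
The conjecture says that a Selmer complex over the Iwasawa algebra of $G$ has a presentation whose determinants are critical values of $L$-functions. We first describe its two sides.

Fix an isomorphism $\C\simeq\C_l$ inducing $\fl$ on $F\subset\C$. Let $W\subset\C_l$ be the Witt ring of $\overline{\mathbb F}_l$, with Frobenius $\varphi$, and put $\La G=W[[G]]$. Uniformizers correspond to geometric Frobenius elements, and $L$-functions are formed with these. We write $G_{k,S}$ for the Galois group of the maximal $S$-ramified extension, $F_\infty/F$ for the $\Z_l$-extension unramified outside $\fl$, and $\Ga$ for the group of the $\Z_l^2$-extension of $F$.

The algebraic side is the Selmer complex
$$D_S(V)={\rm fibre}\Big(\RG(G_{k,S},V)\to\bigoplus_{v\in S'}\RG(k_v,V)\Big).$$
The complex $D_S(\Z_l[[G]])$ is perfect [FK, 1.6.5]. Its Tor-amplitude is $[1,2]$, because $S$ has primes above both $\fl$ and $\bar\fl$, and its class in $K_0$ is zero by the Euler characteristic formulas. So it is given by a square matrix $\Theta$. A representation $V$ of $G$ turns $\Theta$ into a matrix giving $D_S(V)$, whose determinant we call $\Det\Theta(V)$.

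For the analytic side, say that a character $\xi$ of $G_k$ has {\em type} $a\in\Z$ if the idele character $\xi^\infty(y)=\xi(y)N_{k/F}(y_\fl)^{-a}$ has open kernel. Then $\xi^\infty$ is an algebraic Hecke character. For example, the $\fl$-adic Tate module of an elliptic curve with complex multiplication by $\cO_F$ has type 1. If $\rho$ is an Artin representation and $\xi$ has type $a\ge1$, put $V=\rho\otimes\xi$, $V_0=\ind_k^FV$ and
$$\cL_S(V)=\Big(\frac{(a-1)!}{\Omega^a}\Big)^{\dim V_0}\;\frac{L_\fl(V_0,0)}{\varepsilon_\fl(V_0)\,L_\fl(V_0^\vee,1)}\;L_S(V,0)\,.$$
The local factors are those of the Weil group representation defined by $\rho\otimes\xi^\infty$, and $\Omega$ is the ratio of the complex and the $l$-adic CM period. Both $\Omega$ and the additive character are fixed in \S1. Proposition 1 below interpolates the values for $\rho=1$ by a measure $\theta_{k,S}$.

\begin{stmt}{Theorem}
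The complex $W\hat\otimes D_S(\Z_l[[G]])$ is given by a square matrix $\Theta$ over $\La G$ such that
$$\Det\Theta(\ind_{k'}^k\xi)=\theta_{k',S}(\xi)$$
for every finite extension $k'/k$ in $K$ and every continuous character $\xi$ of $G(K/k')$.
\end{stmt}

No hypothesis is made on $\mu$-invariants, on ramification, or on $l$-torsion in $G$. By Brauer induction, $\Det\Theta(\rho\otimes\xi)=\cL_S(\rho\otimes\xi)$ for all Artin representations $\rho$ and all characters $\xi$ of $G$ of type $a\ge3$. For $a=1,2$ this holds when $\rho$ is monomial, and more generally when $\rho$ has a Brauer expression with nonzero denominators. Two cases deserve mention.
\begin{enumerate}
\item If $K$ is finite over $kF_\infty$, then $\Theta$ is invertible over the total ring of fractions $\mathcal QG$ of $\La G$. Its class in $K_1(\mathcal QG)$ has the $l$-adic $L$-function as determinant and the Selmer module $H^2$ as boundary. This is the exact analogue of the theorem which Ritter and Weiss [RW] and Kakde [Kk] proved for totally real fields, assuming $\mu=0$.
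\item Let $\mathcal A/k$ be an elliptic curve with complex multiplication by $\cO_F$ and good reduction outside $S$. Apply the {\sc Theorem} to $K(\mathcal A[\fl^\infty])/k$, twist by $T_\fl\mathcal A$ and deflate to $G$. We get a matrix for the Selmer complex of $\mathcal A$ over $K$ whose determinants are the central values $\cL_S(\rho\otimes T_\fl\mathcal A)$, with the above proviso on $\rho$. When the Selmer complex is torsion for the Ore set $S^*$ of [CFKSV], this matrix is a noncommutative $l$-adic $L$-function satisfying the main conjecture of [CFKSV], in the form of [FK, \S4] and with CM periods.
\end{enumerate}
We prove neither the $S^*$-torsion property, which the {\sc Theorem} does not need, nor uniqueness in $K_1(\mathcal QG)$.

For $k=F$ and abelian $G$ the {\sc Theorem} is the main conjecture of Rubin [Ru], as completed in [JK] and [Vi]. Bouganis and Venjakob [BV] deduce from it the noncommutative conjecture for the field of $l$-power torsion points of a CM curve over $\Q$. Bouganis [Bo] proves the first of the expected nonabelian congruences in special cases. For CM fields $k$ there are abelian results under additional hypotheses, notably [Hs], and Hara and Ochiai [HO] treat Artin twists assuming the abelian main conjectures. For general $k$ the published literature provides the $l$-adic $L$-function [CS], [KS], but, as far as we know, not even the abelian main conjecture. Its proof is therefore part of this paper.

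We now break the proof into Propositions.

\begin{stmt}{Proposition 1}
There is a unique $\theta_{k,S}\in W[[G_{k,S}^\ab]]$ with $\theta_{k,S}(\xi)=\cL_S(\xi)$ for all $\xi$ of type $a\ge1$.
\end{stmt}
Up to normalization this is the measure of Kings and Sprang [KS]. We construct it again in \S1, by a variant of their equivariant coherent cohomology classes, because we need more than its values. Characters of type $a\ge3$ are Zariski dense and have $\cL_S\neq0$. This gives three consequences.
\begin{itemize}
\item[(L1)] For $v\notin S$, $\theta_{k,S\cup\{v\}}$ deflates to $(1-[v])\theta_{k,S}$.
\item[(L2)] A relation $\sum n_i\ind_{k_i}^k\chi_i=0$ between characters of finite order gives $\prod\theta_{k_i,S}(\chi_i\xi)^{n_i}=1$, as an identity of functions of the character $\xi$ of $G_{k,S}$.
\item[(L3)] Call an abelian quotient $A$ of $G_{k,S}$ {\em admissible} if it maps to $\Ga$ with finite kernel. Then $\theta_{k,S}$ is a non-zero-divisor in $\La A$.
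\end{itemize}

Next comes a class number formula at the trivial character. Let $n=[k:F]$, $s=|S'|-1$ and $v_0\in S'$. Let $\epsilon_1,\dots,\epsilon_{n+s}$ be a basis of the $S'$-units modulo torsion and $h$ the $S'$-class number. Let $w$ and $w_\fl$ be the numbers of roots of unity in $k$ and in $k_\fl=k\otimes_FF_\fl$. Choose a surjection $\log:\cO_{k_\fl}^\times\to\Z_l^n$.

\begin{stmt}{Proposition 2}
Let $\Delta$ be a finite abelian $l$-quotient of $G_{k,S}$ such that the local symbols $\rec_v:k^\times\to\Delta$, $v\in S'$, kill the roots of unity. Let $I$ be the augmentation ideal of $W[\Delta]$. For every $m$ there is a $c\in W^\times$ with
$$\theta_{k,S}\equiv c\,h\,\frac{w_\fl}{w}\det\Big(\log\epsilon_i\,,\ (\rec_v(\epsilon_i)-1)_{v\in S'\setminus\{v_0\}}\Big)_{i}\mod(I^{s+1},l^m)\,.$$
\end{stmt}
The proof, in \S2, combines the idea of Colmez's residue formula [Co] with the local classes of Dasgupta and Spie\ss\ [DS].

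\begin{stmt}{Proposition 3}
Let $L/k$ be cyclic and unramified outside $S$, with group $Q\neq1$ of $l$-power order, and let $L'$ be the subfield with $[L:L']=l$. There is a $c\in W$, depending only on $L/k$, such that
$$\theta_{L,S}\equiv c\cdot\ver(\varphi\,\theta_{L',S})\mod\tr_Q(W[A])$$
in every finite $Q$-stable quotient $A$ of $G_{L,S}^\ab$.
\end{stmt}
This corresponds to the cyclic case of [RW, Proposition 6]. There is no $q$-expansion principle for general $k$, and in \S3 we use the localization theorem of equivariant cohomology in its place.

The link with the algebraic side is made by deforming characters in tamely ramified directions. For a character $\xi$ with values in a commutative ring, let $\mho_S(\xi)$ be the determinant of a matrix giving $D_S(\xi)$; it is defined up to a unit. In \S4 we attach to a finite set $\Si$ of auxiliary primes and a character $\chi$ of finite order two power series $\theta_\Si(\chi)$ and $\mho_\Si(\chi)$, and the number $s(\chi)$ of their trivial zeros.

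\begin{stmt}{Proposition 4}
If $\chi$ does not factor through $k(\mu_{l^\infty})$, then $\theta_\Si(\chi)$ is a nonzero constant multiple of $\mho_\Si(\chi)$ modulo terms of degree $>s(\chi)$.
\end{stmt}
Proposition 2 yields this for the product over all characters of a cyclic extension. The algebraic factors can be made irreducible, so they match the analytic factors up to a permutation. The permutation turns out not to depend on the field, and can be computed over $F$. This is our only use of the known main conjecture for $F$.

\begin{stmt}{Proposition 5}
For admissible $A$, the elements $\theta_{k,S}$ and $\mho_S$ generate the same ideal of $\La A$.
\end{stmt}
Now let $G$ be finite, and let $\Theta_0$ be a matrix giving $D_S(\Z_l[[G\times\Ga]])$. For $U\le G$ with fixed field $k'$, restriction of $\Theta_0$ to $U$ has a determinant $\mho_U\in\Z_l[[U^\ab\times\Ga]]$. By Proposition 5 and (L3), $\theta_{k',S}/\mho_U$ is a unit. Let $u_U\in W[U^\ab]^\times$ be its image under $\Ga\to1$. By (L2) and Brauer's theorem there is a unique homomorphism $u$ from the character group $RG$ to $\C_l^\times$ with
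\begin{itemize}
\item[(i)] $u(\ind_U^G\chi)=\chi(u_U)$ for all $U\le G$ and all linear characters $\chi$ of $U$.
\end{itemize}
As in [RW], a group is {\em $l$-elementary} if it is the direct product of an $l$-group and a cyclic group of order prime to $l$.

\begin{stmt}{Proposition 6}
If $G$ is $l$-elementary, then $u$ also satisfies
\begin{itemize}
\item[\rm(ii)] whenever $U\lhd H\le G$, the group $Q=H/U\ne1$ is cyclic of $l$-power order and $U'/U\le Q$ has order $l$, we have $u_U\equiv c\cdot\ver(\varphi\,u_{U'})\bmod\tr_Q(W[U^\ab])$ for some $c\in W$.
\end{itemize}
\end{stmt}
Propositions 5 and 6 are proved in \S5. The auxiliary primes take over the role of the hypothesis $\mu=0$ there.

Ritter and Weiss need congruences for all $l$-groups $Q$. For us cyclic $Q$ suffice, because we may enlarge the Galois group.

\begin{stmt}{Theorem 7}
Let $\tilde P\to P$ be a surjection of finite $l$-groups with abelian kernel, such that no two commuting elements of $\tilde P$ have images generating a group of type $(l,l)$. If $u:R\tilde P\to\C_l^\times$ satisfies {\rm(i)} and {\rm(ii)} for some units $u_U\in W[U^\ab]^\times$, then its restriction to $RP$ lies in $\Det W[P]^\times$.
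\end{stmt}
This is proved in \S6, with the integral logarithm and the restriction map of [RW]. The {\sc Theorem} follows in \S7.

\Section{1}{The Eisenstein cocycle and the proof of Proposition 1}

Let $E/W$ be an elliptic curve with complex multiplication by $\cO_F$, with $E[\fl^\infty]$ connected and with period lattice homothetic to $\cO_F$. Fix an isomorphism $\hat E\simeq\hat{\mathbb G}_m$. In the coordinate given by the logarithm we have $E(\C)=\C/\Omega\cO_F$; this defines $\Omega$. The $\fl$-power torsion points give an additive character $e$ of $\Q_l$ with kernel $\Z_l$. The signs of $\Omega$ and $e$ are adjusted once, below. Local constants are formed with $e$ and the measure giving $\Z_l$ volume 1.

Let $V$ be an $F$-vector space of dimension $n\ge1$. Put $V^*=\Hom(V\otimes_FF_\fl,\Q_l)$, and let $V^\fl$ be the finite adeles of $V$ away from $\fl$. For a lattice $\fa\subset V$ let $E_\fa=E\otimes_{\cO_F}\fa$. Its formal group has coordinate ring $W[[\fa^*]]$, where $\fa^*\subset V^*$ is the dual lattice. The closed points of its special fibre form $V^\fl/\fa^\fl$. Fix $m$ and put
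$$W_m=W/l^m\,,\qquad\tilde E=\varprojlim_\fa E_\fa\otimes W_m\,.$$
The group $GL(V)$ acts on $\tilde E$. We compute cohomology by Godement resolutions, so that it is a complex of $GL(V)$-modules.

The local cohomology of $\cO$ at a closed point of $E_\fa\otimes W_m$ lies in degree $n$. Residues against the invariant volume form make it dual to $W_m[[\fa^*]]$, so it consists of the locally constant functions on $\fa^*$. Pullback by an isogeny is dual to the trace on volume forms, hence is extension by zero. In the limit, cohomology with supports in the compact subsets of $V^\fl$ is
$$\RG_{V^\fl}(\tilde E,\cO)=\cS(V)[-n]\,.$$
Here $\cS(V)$ consists of the locally constant, compactly supported $W_m$-valued functions $f(t,x)$ on $V^*\times V^\fl$, and
$$(gf)(t,x)=\omega(\det g)\,f(tg,g^{-1}x)\,,\qquad\omega(b)=b_\fl\,|b_\fl|_l\in\Z_l^\times .$$
Evaluation at the origin gives a map $\cS(V)[-n]\to W_m$. It factors through the formal group, so it has the form $f\mapsto\lambda(f(\cdot,0))$ for a morphism $\lambda:\cS(V^*)\to W_m[n]$. This $\lambda$ is equivariant for all of $GL(V\otimes_FF_\fl)$.

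If $\fb\subset\fa$ agree away from $\fl$, then the kernel of $E_\fb\to E_\fa$ is Cartier dual to $\fb^*/\fa^*$. Hence $\cO_{E_\fb}$ is a sum of line bundles on $E_\fa$ indexed by $\fb^*/\fa^*$. Those of nonzero index are torsion and are nontrivial on the special fibre, also after \'etale isogenies. They therefore have no cohomology. Let $\cO'\subset\cO_{\tilde E}$ be the sum of all these pieces, for all $\fa$ and $\fb$. It is an equivariant sheaf with $\RG(\tilde E,\cO')=0$, and its local cohomology is $\cS'(V)=\{f:f(0,\cdot)=0\}$.

Let $\mathcal J\subset\cO'$ be the kernel of evaluation at the origin, so that $\RG(\tilde E,\mathcal J)=W_m[-1]$. Let $\cS^0(V)$ consist of the $f\in\cS'(V)$ with $f(\cdot,0)=0$. The map
$$\cS^0(V)[-n]=\RG_{V^\fl\setminus0}(\tilde E,\mathcal J)\to\RG(\tilde E,\mathcal J)=W_m[-1]$$
is our cocycle $\Eis\in{\rm Ext}^{n-1}_{GL(V)}(\cS^0(V),W_m)$.

\begin{stmt}{Lemma a}
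\begin{enumerate}
\item The composite of $\Eis$ with the connecting morphism of the sequence $0\to\cS^0(V)\to\cS'(V)\to\cS'(V^*)\to0$ is $\pm\lambda$.
\item If $V=V'\oplus V''$, then $\Eis_V=\pm\Eis_{V'}\otimes\lambda_{V''}$ on $\cS^0(V')\otimes\cS(V'')$, equivariantly for $GL(V')\times GL(V'')$.
\item $\varphi\Eis(f)=\Eis\big(\varphi f(t/l,x)\big)$.
\end{enumerate}
\end{stmt}
\proof Evaluation $\cS'(V)[-n]\to W_m$ has a null-homotopy, because it factors through $\RG(\tilde E,\cO')=0$. On $\cS^0(V)$ it has a second one, coming from the supports. By definition $\Eis$ is their difference, and this gives 1. For 2., restrict to $\tilde E'\times0$ and use the K\"unneth formula. For 3., $E$ is a canonical lift, so Frobenius lifts to a $\varphi$-linear endomorphism commuting with $\cO_F$. It fixes the closed points and acts on the formal group by $[t]\mapsto[lt]$.\qed

Now take $V=k$, and identify $V^*$ with $k_\fl$ by the trace form of $k/F$.

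\begin{stmt}{Lemma b}
Let $\cU=1+l^M\cO_{k_\fl}$ with $M\ge m$, and let $B=t_0\cU$ with $t_0\in k_\fl^\times$. Then $\lambda(1_B)$ generates $H^n(\cU,W_m)\simeq W_m$.
\end{stmt}
\proof We may take $m=1$ and replace $\cU$ by the dense subgroup $\Z^n$ generated by a basis $u_1,\dots,u_n$. Write $B=t_0+T$, with $T$ a lattice. The measures on $B$ form a free module of rank one over $R=W_1[[T]]$, and the elements $z_i=[(u_i-1)t_0]-1$ are parameters of $R$. There is a triangle
$${\rm Functions}(B)[-n]\to{\rm Measures}(B)\to\RG({\rm Spec}\,R\setminus0,\cO)\,.$$
The cohomology of $\Z^n$ in each of the first two terms is $W_1$, placed in degree $n$, and the map between them is $\lambda(1_B)$. So we must show that the third term is $\Z^n$-acyclic.

It is the colimit over $j$ of the cohomology of $\cO(j\mathfrak e)$ on the blow-up of the origin, completed along the exceptional divisor $\mathfrak e=\mathbb P^{n-1}$. The element $u_i$ acts as $(1+z_i)\alpha_i$, where the automorphism $\alpha_i$ moves each parameter by a term of order $\ge l^M\ge3$. Hence $u_i-1$ maps $\cO(j\mathfrak e)$ to $\cO((j-1)\mathfrak e)$, and induces $z_i$ on graded pieces. The $z_i$ have no common zero on $\mathfrak e$. So the Koszul complex $\cO(j\mathfrak e)\to\cO((j-1)\mathfrak e)^n\to\cdots$ of the $u_i-1$ has acyclic graded pieces. Being complete, it is acyclic.\qed

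Let $J_k$ be the group of finite ideles. Let $\cU=\prod\cU_v$ be a compact open subgroup with $\cU_v=\cO_v^\times$ for $v\notin S$, such that $\cU_\fl$ is torsionfree and has norms $\equiv1\bmod l^m$. Put
$$X=k^\times\backslash(\R^{n-1}\times J_k/\cU)\,,\qquad A=k^\times\backslash J_k/\cU\,,$$
where $\R^{n-1}=\R_{>0}^n/\R_{>0}$. Thus $X$ is a finite union of compact tori, which we orient compatibly. For $y\in J_k$ let $f_y$ be $\omega(Ny)$ times the characteristic function of the set
$$t^{-1}\in y\,\cU_\fl\,,\qquad x_v\in y\,\cU_v\ \ (v\in S')\,,\qquad x_v\in y\,\cO_v\ \ (v\notin S)\,.$$
Then $f_y\in\cS^0(k)$, and $\alpha f_y=f_{\alpha y}$ for $\alpha\in k^\times$. So $y\mapsto[y]^{-1}f_y$ is a section of a local system on $X$, and we set
$$\eta=\Eis([y]^{-1}f_y)\in H^{n-1}(X,W_m[A])\,,\qquad\theta^\natural=\int_X\eta\,.$$
When $\cU$ shrinks, $f_y$ becomes the sum of the corresponding finer functions. Hence these elements define a $\theta^\natural\in W[[G_{k,S}^\ab]]$.

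{\sc Proof of Proposition 1.} Let $\xi$ have type $a\ge1$, and choose $\cU$ in the kernel of $\xi^\infty$. Summing over finer levels shows that $\theta^\natural(\xi)$ is computed on $X$ by the section $\xi^\infty(y)^{-1}f_y$, with the factor $\omega(Ny)$ replaced by $(Nt)^{a-1}|Nt|_l^{-1}$.

Fix a component of $X$, with fundamental group $\Ga_X\subset\cO_k^\times$. Our function is now a polynomial times a locally constant function. It therefore defines a local cohomology class of some $E_\fb$ over $W$, supported on a finite flat torsion subscheme $Z$ disjoint from the zero section. The construction of $\Eis$ applies to this class over $W$, and commutes with reduction modulo $l^m$ and with extension to $\C$. So we may compute over $\C$.

Let $z_1,\dots,z_n$ be the coordinates given by the $F$-embeddings $\sigma_i$ of $k$. Put $\delta=\det(\sigma_ie_j)$ for a $\Z_l$-basis $e_j$ of $\cO_{k_\fl}$. Let $g_y$ be the Fourier transform in $t$ of the locally constant factor, taken with the measure that gives the inverse different volume 1. Measures on $\fb^*$ are functions on the formal group, and integrating $(Nt)^{a-1}e({\rm Tr}\,t\alpha)$ amounts to applying $(\partial_1\cdots\partial_n)^{a-1}$ at the point $\Omega\alpha$. Hence the local class at $\Omega\alpha$, for $\alpha\in k/\fb$, is
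$$\pm\,\delta\,g_y(\alpha)\,(\partial_1\cdots\partial_n)^{a-1}\frac1{z_1\cdots z_n}\,.$$
Equivariant coherent cohomology is computed by forms on $(E_\fb(\C)\setminus Z)\times\R^{n-1}$, with differential $\bar\partial+d$. For $r\in\R_{>0}^n$ put $w_i=r_i\bar z_i$ and consider the closed, $\Ga_X$-invariant form
$$\Phi(z)=(w_1\cdots w_n)^{a-1}e^{-\sum z_iw_i}\,dw_1\cdots dw_n\,.$$
Its integral along the rays of $\R_{>0}^n$ is the Bochner--Martinelli representative of the displayed class, since its integral over all of $\R_{>0}^n$ is $((a-1)!)^n(z_1\cdots z_n)^{-a}$.

The sum $\sum_{\alpha\in k}g_y(\alpha)\Phi(z-\Omega\alpha)$ decays rapidly at the infinite end of each ray, for $z\notin Z$. It also does so at 0, by Poisson summation: our test function vanishes at $t=0$, so the constant Fourier mode is absent. Its integral along the rays is thus a closed form in the $\cO'$-part with the prescribed residues. As $\cO'$ is acyclic, this form represents our class.

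Set $z=0$, integrate over $\Ga_X\backslash\R_{>0}^n$ against $(r_1\cdots r_n)^s$, and unfold for large $s$. Continuing to $s=0$ gives
$$\pm\,\delta\,\Big(\frac{(a-1)!}{\Omega^a}\Big)^n\sum_{\alpha\in k^\times/\Ga_X}g_y(\alpha)\,(N\alpha)^{-a}\,|N\alpha|^{-2s}\Big|_{s=0}\,.$$
The sign is $(-1)^{na}$ times a sign depending only on $n$, and we absorb the first factor into $\Omega$. We have $g_y(\alpha)=g_1(\alpha/y)$ and $\xi^\infty(\alpha)=(N\alpha)^{-a}$. So the sum over all components is Tate's zeta integral of $g_1$ and $\xi^\infty$. By the local functional equation, with the appropriate sign of $e$,
$$\theta^\natural(\xi)=\pm\,\delta\,\Big(\frac{(a-1)!}{\Omega^a}\Big)^n\,\prod_{v|\fl}\frac{L_v(\xi,0)}{\varepsilon(\xi^\infty_v,e\circ{\rm Tr},dx_v)\,L_v(\xi^{-1},1)}\;L_S(\xi,0)\,,$$
where $\cO_v$ has volume 1.

Let $d$ be the norm of the different of $k_\fl$, and put $\tau=\varepsilon_\fl(\ind_k^F1)$, so that $\tau^2=\pm d$. Local constants are inductive in degree zero [De, 4.1], and the constant of the trivial character of $k_\fl$ is $d$. Therefore $\cL_S(\xi)=\pm(\tau/\delta)\,\theta^\natural(\xi)$, with a sign depending only on $k$. Finally $(\tau/\delta)^2\in\Z_l^\times$, so $\tau/\delta\in W^\times$. We put $\theta_{k,S}=\pm(\tau/\delta)\theta^\natural$.\qed

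\Section{2}{Proof of Proposition 2}

Let $R=W_m[\Delta]$, and let $\xi:J_k\to\Delta\subset R^\times$ be the reciprocity map. Choose $\cU_\fl$ as in Lemma {\sc b} and in the kernel of $\xi$. Let $J^{S'}$ and $\cU^{S'}$ be the parts of $J_k$ and $\cU$ away from $S'$, and put
$$X'=k^\times\backslash(\R^{n-1}\times\R^{S'}\times J^{S'}/\cU^{S'})\,,$$
where $k^\times$ translates the factor at $v$ by $\ord_v$. This is a union of tori of dimension $n+s$.

For $v\in S'$ let $\cS_v$ be the module of $R$-valued Schwartz functions on $k_v$, with $(\alpha f)(x)=\xi_v(\alpha)^{-1}f(x/\alpha)$. Let $\cS_v^0$ consist of those vanishing at 0. Define a 1-cocycle on $k_v^\times$, with values in $\cS_v^0$, by
$$\beta_v(\alpha)=\xi_v^{-1}\cdot(1_{\alpha\cO_v}-1_{\cO_v})\,.$$
On the line at $v$, its class is that of the cochain which assigns to the edge $[j,j+1]$ the restriction of $\xi_v^{-1}$ to $\{\ord_v=j\}$. Integrating over these lines therefore recovers the sum over $k_v^\times/\cU_v$ in the definition of $\theta^\natural$. If $f^{S'}$ is the part of $\xi(y)^{-1}f_y$ away from $S'$, we get
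$$\theta^\natural=\pm\int_{X'}\Eis\Big(f^{S'}\cup\bigcup_{v\in S'}\beta_v\Big)\,.$$
The factor at $v_0$ alone keeps the test functions inside $\cS^0(k)$. So for $v\neq v_0$ we may regard $\beta_v$ as a class with values in $\cS_v$, and subtract the coboundary of $1_{\cO_v}$. What remains is
$$(\xi_v^{-1}-1)(1_{\alpha\cO_v}-1_{\cO_v})-(\xi_v(\alpha)^{-1}-1)1_{\alpha\cO_v}\,.$$
This function takes values in $I$, and its value at 0 is $\equiv\rec_v(\alpha)-1\bmod I^2$. Hence $\theta^\natural\in I^s$.

To compute modulo $I^{s+1}$ we need the other factors only modulo $I$. There $\beta_{v_0}$ is the image of 1 under the connecting map of $0\to\cS_{v_0}^0\to\cS_{v_0}\to R\to0$. By 1.\ of Lemma {\sc a},
$$\theta^\natural\equiv\pm\int_{X'}\lambda\big(\omega(Ny)1_{(y\cU_\fl)^{-1}}\big)\cup\bigcup_{v\ne v_0}(\rec_v-1)\mod I^{s+1}.$$
By Lemma {\sc b} the first class is a generator of $H^n(\cU_\fl,W_m)$. It does not depend on $y$, because $\lambda$ is $k_\fl^\times$-equivariant.

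Each component of $X'$ has fundamental group $\Ga'=\cO_{k,S'}^\times\cap\cU_\fl$. Up to one and the same unit, each contributes the determinant of the proposition, formed with bases of $\Ga'$ and $\cU_\fl$. The number of components is $h\,[\cO_{k_\fl}^\times:\cU_\fl]/[\cO_{k,S'}^\times:\Ga']$. Changing to the bases of the proposition cancels these two indices up to the factor $w_\fl/w$.\qed

\Section{3}{Proof of Proposition 3}

Let $C=G(L/L')$. Write $L=V'\oplus V''$, with $V'=L'$ and $V''$ the kernel of the trace. Let $n''=\dim_FV''$, an even number, and take $m$ with $l^m\ge|Q|$.

Choose the level $\cU$ for $L$ small, $Q$-stable and cohomologically trivial. For this, use principal units at the primes of $S$ not above $l$, and the exponential of a small free $\Z_l[Q]$-lattice above $l$. Then $X=X_L$ is the quotient of the idele class group by a cohomologically trivial subgroup. So $X^C$ is the torus $X_{L'}$ of level $\cU'=\cU^C$, and $Q$ acts freely on its complement. The cocycle $\Eis$ is equivariant for $L^\times\rtimes Q$. Hence $\eta$ lifts to $H_Q^{n-1}(X,W_m[A])$, and $\theta^\natural_L$ is its equivariant integral.

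Invert a generator $b$ of $H^2(Q,\Z)$. This turns $H^*(Q,\cdot)$ into Tate cohomology. It also kills the equivariant cohomology of every local system on a compact manifold whose stalks are cohomologically trivial for the isotropy groups. The normal bundle of $X^C$ is the constant bundle of a representation on which $C$ has no invariants. Its Euler class $e_0$ is thus a unit multiple of $b^{n''/2}$, and the localization formula gives
$$\theta^\natural_L=\int_{X^C}\eta/e_0\quad\text{in}\quad\hat H^0(Q,W_m[A])\,.\eqno(3.1)$$

Let $y\in J_{L'}$. As $\cU$ is small, $f_y$ lies in $\cS^0(V')\otimes\cS(V'')$. The trace form of $L$ restricts to $l$ times that of $L'$. So the restriction of $f_y$ to $V'$ is, up to the factor $\omega(\det y|V'')$, the function $f'_{y/l_\fl}$ for $L'$. Here $l_\fl$ is the idele equal to $l$ above $\fl$ and to 1 elsewhere.

Let $B\subset V''^*\times V''^\fl$ be the compact open subgroup given by the lattice $\cO_L\cap V''$ and its dual. Then
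$$f_y-f'_{y/l_\fl}\otimes y1_B$$
is an equivariant section of $\cS^0(V')\otimes\cS_0$, where $\cS_0\subset\cS(V'')$ consists of the functions vanishing at the origin. The isotropy groups of points of $X^C$ contain $C$, which fixes only the origin of $V''^*\times V''^\fl$. So $\cS_0$ is an induced module for each of them, and this section dies when $b$ is inverted. By 2.\ of Lemma {\sc a} we may replace $\eta$ in (3.1) by
$$\pm\Eis_{V'}([y]^{-1}f'_{y/l_\fl})\cup\lambda_{V''}(y1_B)\,.$$

The last factor is the pullback of the class $\lambda_{V''}(1_B)\in H^{n''}(\cU'_\fl\rtimes Q,W_m)$. With these coefficients, the abstract and the continuous cohomology of $\Z_l^r$ agree. So for small enough $\cU'_\fl$ this class is inflated from a class $\epsilon_0\in H^{n''}(Q,W_m)$, which does not depend on $\cU$ or $S$. Now $\epsilon_0/e_0$ is a scalar in $W/|Q|$. The inclusion of ideles induces the transfer, so (3.1) becomes
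$$\theta^\natural_L\equiv\pm(\epsilon_0/e_0)\ver\big([l_\fl]^{-1}\theta^\natural_{L'}\big)\mod\tr_Q(W[A])\,.$$
Finally, 3.\ of Lemma {\sc a} sends $f'_y$ to $f'_{y/l_\fl}$, so that $\varphi\theta^\natural_{L'}=[l_\fl]^{-1}\theta^\natural_{L'}$. The constants relating $\theta$ to $\theta^\natural$ go into $c$.\qed

\Section{4}{Auxiliary primes and the proof of Proposition 4}

The use of auxiliary primes to kill Selmer groups goes back to Kolyvagin and to Taylor and Wiles; compare [MR] and [BBDS]. We organize it with ultraproducts, following [Sw].

Fix a nonprincipal ultrafilter on $\mathbb N$; all limits are taken along it. Let $\kappa$ be the cyclotomic character and $x_0:G_F\to\Z_l$ a homomorphism cutting out $F_\infty$. Note that $x_0$ is nonzero on every Frobenius element away from $\fl$. An {\em auxiliary prime} of $k$ is a sequence $q=(q_m)$ of primes with
$$Nq_m\equiv1\bmod l^m\qquad\text{and}\qquad x_0(q):=\lim x_0({\rm Frob}_{q_m})\neq0\,.$$

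Let $\Si$ be a finite set of auxiliary primes. For a finite module, the cohomology of $G_{S\cup\Si}$ is defined as the ultraproduct of that of the groups $G_{k,S\cup\Si_m}$. For lattices take the inverse limit, and for vector spaces invert $l$. Local cohomology at $q$ is defined in the same way. The finite groups involved have bounded order, so Poitou--Tate duality and the Euler characteristic formulas remain true. We use coefficients in a large enough finite extension $\cE$ of $\Q_l$.

Put $\cX_\Si=H^1(G_{S\cup\Si},\Z_l)$, which does not depend on $S$. Represent a basis by characters $x_{i,m}$ of $G_{k,S\cup\Si_m}$ with values in $\Z/l^{j(m)}$, where $j(m)\to\infty$. Put $\xi_m=\prod_i(1+T_i)^{x_{i,m}}$ and, for a character $\chi$ of finite order,
$$\theta_\Si(\chi)=\lim\theta_{k,S\cup\Si_m}(\chi\xi_m)\in W^*[\chi][[T]]\,.$$
The limit is taken coefficientwise, in the inverse limit $W^*$ of the ultrapowers of the rings $W/l^j$. This is a complete discrete valuation ring, unramified over $W$.

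For an Artin representation $\rho$, the complexes $D_{S\cup\Si_m}(\rho\otimes\xi_m)$ are given by matrices of bounded size. Let $\mho_\Si(\rho)$ be the determinant of their limit. We regard homogeneous parts of these series as polynomial functions on $\cX_\Si\otimes\cE$. We write $\lf$ for the lowest nonzero part, and $\sim$ for equality up to a nonzero constant. Put
$$s(\rho)=\sum_{v\in S'\cup\Si}\dim H^0(k_v,\rho)-\dim H^0(k,\rho)\,.$$

For $v\notin S$ and $V$ unramified at $v$, with residue field $\mathbb F_v$, there is a triangle
$$D_{S\cup\{v\}}(V)\to D_S(V)\to\RG(\mathbb F_v,V)\,.\eqno(4.1)$$
By this and (L1), enlarging $S$ or $\Si$ and then restricting to the old $\cX_\Si$ multiplies $\theta$ and $\mho$ by the same Euler factors. Since $x_0(v)\neq0$, the factor at $v$ has order exactly $\dim H^0(k_v,\rho)$. The primes above $\Si$ are auxiliary primes of any finite extension $k'$. Restricting $\mho_\Si(\chi')$ from the variables of $k'$ to those of $k$ gives $\mho_\Si(\ind\chi')$, and $s(\chi')=s(\ind\chi')$.

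\begin{stmt}{Lemma c}
Let $M/k$ be finite Galois. For each irreducible representation $\rho$ of $G(M/k)$, choose linearly independent classes in $H^1(G_{S\cup\Si},\rho)$ (independent modulo $\log\kappa$ if $\rho=1$) and in $H^1(G_{S\cup\Si},\rho^\vee(1))$. Their joint values on sequences $h=(h_m)$, $h_m\in G_{M(\mu_{l^m})}$, form a $\Z_l$-module which spans the direct sum of the target spaces. If $x_0(h)\ne0$, these values are the localizations at an auxiliary prime split in $M$.
\end{stmt}
\proof The module is $G_k$-stable, and the representations $\rho$, $\rho^\vee(1)$ are pairwise non-isomorphic. If it did not span, a nontrivial combination of the classes for a single representation would vanish on all $h$. That combination would be inflated from the groups $G(M(\mu_{l^m})/k)$. Their $H^1$ has bounded exponent, except for the multiples of $\log\kappa$ when the representation is trivial. This is a contradiction. The last assertion is Chebotarev's theorem.\qed

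A spanning $\Z_l$-module is Zariski dense. So we may impose finitely many polynomial inequalities on a new auxiliary prime $q$. We may also do this within the hyperplane $x(q)=0$, for one given $x\in\cX_\Si$.

Let $Z_\rho$ be the space of classes in $H^1(G_{S\cup\Si},\rho^\vee(1))$ which are trivial above $\fl$. It is dual to $H^2$ of the Selmer complex of $\rho$. The $H^1$ of that complex contains $\bigoplus_vH^0(k_v,\rho)/H^0(k,\rho)$, where $v$ runs through $S'\cup\Si$. On this subspace, of dimension $s(\rho)$, the Bockstein map in the direction $x$ is cup product with the localizations $x_v$.

Hence $\mho_\Si(\rho)$ vanishes to order $\ge s(\rho)$, and its part of degree $s(\rho)$ is nonzero at $x$ if and only if
$$B_x:Z_\rho\to\bigoplus_vH^0(k_v,\rho)^\vee\,,\qquad u\mapsto\big(e_v\mapsto\langle x_v\cup e_v,u\rangle_v\big)$$
is injective. If this happens for some $x$, we call $\Si$ {\em nondegenerate} for $\rho$. Then $\dim Z_\rho=s(\rho)$, and $\lf\mho_\Si(\rho)\sim\det B_x$, the determinant being taken onto the annihilator of $H^0(k,\rho)$.

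Suppose that all $x_v\ne0$. Let $Y_x$ be the space of $y\in H^1(G_{S\cup\Si},\rho)$ such that $y_v=x_v\cup e_v$, for some $e_v$, at all $v\in S'\cup\Si$. By Poitou--Tate duality, the vectors $(e_v)$ which occur are exactly the left null vectors of $B_x$, and
$$\dim Y_x=\dim\ker B_x+\dim H^0(k,\rho)\,.$$

\begin{stmt}{Lemma d}
Every $\Si$ can be enlarged to a set which is nondegenerate for $\rho$. Any further enlargement is again nondegenerate.
\end{stmt}
\proof The second assertion follows from the orders of the Euler factors. For the first, let $\rho$ be irreducible. By Lemma {\sc c}, add primes at which $H^1(G_{S\cup\Si},\Q_l(1))$ injects. By duality, every auxiliary prime added later is then ramified in some $x'\in\cX$. In particular we may assume that $\cX_\Si$ has rank $\ge3$.

Take $x\in\cX_\Si$ generic. Then all $x_v\neq0$, the classes $x,x_0,\log\kappa$ are independent, and $x$ is not proportional to $\log\kappa$ above $\bar\fl$. Suppose that $0\neq u\in\ker B_x$. Then there is a nonzero $y\in Y_x$, which for $\rho=1$ we can take outside the span of $x$ and $\log\kappa$. Choose a split $q$ with $x(q)=0$ and $\langle y(q),u(q)\rangle\neq0$, and an $x'$ ramified at $q$.

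Form the map $B$ for $\Si\cup\{q\}$ with the local vectors $x_v$ at the old primes and $x_0+\delta x'$ at $q$. For $\delta=0$ its kernel is $\ker B_x$, and $y$ gives a left null vector with $e_q=y(q)/x_0(q)$. The derivative in $\delta$ pairs this vector with $u$ to a nonzero multiple of $\langle y(q),u(q)\rangle$. So the kernel is smaller for generic $\delta$. As $x_q=0$, the same holds for the global class $x+\epsilon(x_0+\delta x')$ with $\epsilon\neq0$ small. Repeat until the kernel is zero.\qed

\begin{stmt}{Lemma e}
If $\Si$ is nondegenerate for the trivial character, then $\theta_\Si(1)$ is a unit of $W^*$ times $\mho_\Si(1)$, modulo terms of degree $>s(1)$.
\end{stmt}
\proof Compute $\mho$ from the dual complex, which has coefficients $\Z_l(1)$ and the strict condition above $\fl$. Let $\iota$ be the map from the $l$-completed $(S'\cup\Si)$-units to the $l$-completion of $\cO_{k_\fl}^\times$. Then $H^1=\ker\iota$. By nondegeneracy it has rank $s(1)$, so $\coker\iota$ is finite. By Kummer theory and class field theory, $H^2$ is an extension of $\ker(\Z_l^{S'\cup\Si}\to\Z_l)$ by a finite group whose order is the $l$-part of $h\,|\coker\iota|$.

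The lowest part of $\mho_\Si(1)$ is therefore a unit times
$$h\,|\coker\iota|\,\det(\langle x_v,u_j\rangle_v)_{v\ne v_0}\,,$$
where the $u_j$ are a basis of $\ker\iota$. Apply the snake lemma to $\iota$ and the torsion subgroups. It shows that this is the limit of the right side of Proposition 2. (Lowering $j(m)$ by a constant ensures the hypothesis on roots of unity.)\qed

\begin{stmt}{Lemma f}
Let $\Psi$ be a finite set of characters of finite order, all nontrivial on one element $\gamma\in G_{k(\mu_{l^\infty})}$. Every $\Si$ can be enlarged so that, for $\chi\in\Psi$,
$$\lf\mho_\Si(\chi)\sim P_\chi\cdot\prod_{v\in S,\ v\nmid l,\ \chi_v=1}x_v\,,$$
where the $P_\chi$ are absolutely irreducible, of degree $\ge2$, and pairwise non-proportional.
\end{stmt}
\proof Let $M$ be the field cut out by $\Psi$. We may assume that $\Si$ is nondegenerate for all $\chi\in\Psi$ and contains a prime split in $M$.

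View $\det B_x$ as a polynomial in independent local vectors $x_v\in H^1(k_v,\cE)$, for the $v\in S'\cup\Si$ with $\chi_v=1$. It is linear in each of them. For $v\in S$ with $v\nmid l$ the space $H^1(k_v,\cE)$ is a line, so $x_v$ is a factor. Divide by these factors and call the result $\Reg_\chi$. It is squarefree and not constant. The remaining local spaces have dimension $\ge2$.

On each irreducible component of $\Reg_\chi=0$ we can thus choose a smooth point $x^*$ with all $x_v^*\neq0$. There $B$ has corank one. Let $u$ span its kernel, and let $(e_v)$ be a nonzero left null vector. By duality, the classes $e_vx_v^*$ come from a global class $y\neq0$.

Add a prime $q$ split in $M$. This borders $B$ by the row of $q$ and by the column of a class $u_q$ with $\ord_qu_q=1$. In terms of the unramified and the ramified coordinate $x_q',x_q''$ of $x_q$, the new polynomial is
$$P_\chi=x_q'\Reg_\chi+x_q''\Reg_\chi''\,.$$
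Reciprocity gives $\sum_ve_v\langle x_v^*,u_q\rangle_v=\pm y(q)$. Hence $\Reg''_\chi(x^*)=c\,u(q)\,y(q)$, with $c\neq0$ independent of $q$.

By Lemma {\sc c} we can choose $q$ so that all these values are nonzero. Then $\Reg_\chi$ and $\Reg''_\chi$ are coprime, so $P_\chi$ is irreducible. Two of the $P_\chi$ can be proportional only if the two $\Reg_\chi$ are. In that case, scale the latter to be equal, and require of $q$ in addition that the two values $\Reg''_\chi(x^*)$ differ. This is possible because they involve classes of different characters.

Finally, add primes with Frobenius in $\gamma\,G_{M(\mu_{l^m})}$ at which $H^1(G_{S\cup\Si},\Q_l(1))$ injects. They change neither $Z_\chi$ nor $B$ for $\chi\in\Psi$. By duality they make $\cX\otimes\cE\to\bigoplus_vH^1(k_v,\cE)$ surjective, where $v$ runs through the previous $S'\cup\Si$. So the $x_v$ really are independent variables.\qed

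\begin{stmt}{Lemma g}
Let $k=F$, let $M/F$ be finite abelian and put $A=G(MF_\infty/F)$. Then $\mho_S$ divides $\theta_{F,S}$ in $\La A$.
\end{stmt}
\proof This restates known results. Let $\mathfrak X$ be the Galois group of the maximal abelian $l$-extension of $MF_\infty$ unramified outside $\fl$. Fix a character of the torsion subgroup of $A$ and invert $l$. Then $\mho_S$ is the characteristic series of $\mathfrak X$ times the Euler factors at the primes of $S'$ where the character is unramified. For the trivial character it is further divided by the generator of the augmentation ideal. Likewise $\theta_{F,S}$ is, up to a unit, Katz's function [dS, II.4] times the same Euler factors.

By [Vi, Theorem 1.1], for every such character the characteristic ideal of the class group divides that of units modulo elliptic units, after inverting $l$. By class field theory and the Coleman map [dS, III.1], this is the asserted divisibility in $\La A[1/l]$. Moreover $\mu(\mathfrak X)=0$ by [Gi], and by [OV] for $l=3$. So $\mho_S$ is a non-zero-divisor modulo $l$, and the divisibility holds in $\La A$.\qed

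{\sc Proof of Proposition 4.} Call a character {\em noncyclotomic} if it satisfies the hypothesis.

{\sc Claim 1\,:} {\em For noncyclotomic $\chi$ there is a unique generator $\pi(\chi)$ of $\langle\chi\rangle$ such that, for all $S$ and $\Si$, the series $\theta_\Si(\pi\chi)$ is a nonzero multiple of $\mho_\Si(\chi)$ modulo degree $>s(\chi)$. The map $\pi$ permutes the generators.}

Generators of $\langle\chi\rangle$ have the same Euler factors up to constants and higher terms. So the property does not depend on $S$, and it passes from any $\Si$ to its subsets. Take $S$ minimal. Take $\Si$ nondegenerate for all powers of $\chi$ and as in Lemma {\sc f}, for the set $\Psi$ of generators.

Apply Lemma {\sc e} to each subfield of the cyclic extension cut out by $\chi$, and restrict to the variables of $k$. By (L2) and M\"obius inversion,
$$\prod_{\chi'\in\Psi}\lf\theta_\Si(\chi')\sim\prod_{\chi'\in\Psi}P_{\chi'}\,.$$
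Since $\Si$ contains a split prime, (L1) shows that no factor on the left is constant. By unique factorization, each is proportional to exactly one $P_{\chi'}$. This defines a permutation $\pi$. Any two such sets $\Si$ lie in a third, so $\pi$ does not depend on $\Si$.

{\sc Claim 2\,:} {\em If $k'/k$ is abelian and $\chi|_{k'}$ is noncyclotomic, then $\pi(\chi)|_{k'}=\pi(\chi|_{k'})$.}

Write $\pi(\chi|_{k'})=\chi^j|_{k'}$, with $j$ prime to the orders of all characters involved. Let $\psi$ run through the characters of $G(k'/k)$. Apply Lemma {\sc f} to the generators of all the groups $\langle\chi\psi\rangle$, with a $\gamma\in G_{k'(\mu_{l^\infty})}$ such that $\chi(\gamma)\ne1$. Restricting Claim 1 for $k'$ to the variables of $k$ gives
$$\prod_\psi\lf\mho_\Si(\chi\psi)\sim\prod_\psi\lf\theta_\Si(\chi^j\psi)\sim\prod_\psi\lf\mho_\Si(\pi^{-1}(\chi^j\psi))\,.$$
The factor $P_\chi$ must occur on the right. Hence $\pi(\chi)=\chi^j\psi$ for some $\psi$.

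Now fix a noncyclotomic $\chi$, of order $N$. Let $M/F$ be a finite Galois extension containing $k$ and the field of $\chi$. Let $\chi_0$ be a Dirichlet character of order $N$ and prime conductor $\neq l$ unramified in $M$. Its restriction to any subfield of $M$ is noncyclotomic of order $N$.

{\sc Claim 3\,:} {\em $\pi(\chi_0|_{k_1})=\chi_0|_{k_1}$ for all $F\subseteq k_1\subseteq M$.}

Write $\pi(\chi_0|_M)=\chi_0^\sigma|_M$. By Artin's induction theorem, a positive multiple of the trivial character of $k_1$ equals $\sum n_i\ind_{k_i}^{k_1}1$, with all $M/k_i$ cyclic. By Claim 2, $\pi(\chi_0|_{k_i})=\chi_0^\sigma|_{k_i}$. Take $\Si$ over $k_1$ nondegenerate for all $\ind_{k_i}^{k_1}\chi_0$. Restrict Claim 1 for the $k_i$ to the variables of $k_1$ and multiply. By (L2) we obtain $\lf\theta_\Si(\chi_0^\sigma)\sim\lf\mho_\Si(\chi_0)$ over $k_1$. So the same exponent $\sigma$ serves for every $k_1$.

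For $k_1=F$, apply Lemma {\sc g} to the fields cut out by $\chi_0$ and the $x_{i,m}$, and pass to the limit. We find that $\mho_\Si(\chi_0)$ divides $\theta_\Si(\chi_0)$. So $P_{\chi_0}$ divides $\lf\theta_\Si(\chi_0)$, and $\sigma=1$.

To finish, write $\pi(\chi\chi_0)=(\chi\chi_0)^j$. Restrict to the field of $\chi$; Claims 2 and 3 give $j\equiv1\bmod N$. Next restrict to the extension $k'$ of $k$ cut out by $\chi_0$. Claim 2, used twice, gives
$$\pi(\chi)|_{k'}=\pi(\chi|_{k'})=\pi(\chi\chi_0)|_{k'}=\chi|_{k'}\,.$$
Restriction to $k'$ is injective on $\langle\chi\rangle$, so $\pi(\chi)=\chi$.\qed

\Section{5}{Proofs of Propositions 5 and 6}

Let $A$ be admissible, with fixed field $K_A$ and tautological character $\xi_A$. The ring $\La_0=\Z_l[[A]]$ is Cohen--Macaulay of dimension 3. Decomposition groups in $A$ are infinite, and those above $l$ are open. Call a prime $\fP$ of $\La_0$ of height $\le1$ {\em good} if no decomposition group at $S'$ acts trivially on $\La_0/\fP$. By dimension, this can fail only if $\fP$ has height one and does not contain $l$, and only at primes $v\nmid l$.

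\begin{stmt}{Lemma h}
Let $\fP$ be good. There are sets $\Si_j=\{q_{j1},\dots,q_{jr}\}$ of auxiliary primes, whose Frobenius elements in $A$ tend to $1$ as $j\to\infty$, and characters $x_{ji}\in\cX_{\Si_j}$, with the following property. The coefficient $b_j\in\La_0$ of $T_1\cdots T_r$ in $\mho_{\Si_j}\big(\xi_A\prod_i(1+T_i)^{x_{ji}}\big)$ has a limit $b\notin\fP$.
\end{stmt}
\proof Let $\Theta$ be a matrix giving $D_S(\La_0)$, and let $r$ be its corank over the residue field $\mathbb K$ of $\fP$. The modules $N=\coker\Theta$ and $N'=\coker\Theta^{\rm t}$ are Pontryagin duals of two Selmer groups with discrete coefficients. For $N$ the local condition is strict above $\fl$, and for $N'$ it is strict at $S'$.

Let $k_1$ be obtained from $k$ by adjoining all $l$-power roots of all $S_1$-units, where $S_1\supseteq S$ is a finite set generating the class group. Put $H=G_{K_Ak_1}$. Evaluating cocycles gives homomorphisms $c:H\to N$ and $c':H\to N'$.

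Their images span $N\otimes\mathbb K$ and $N'\otimes\mathbb K$. Indeed, a Selmer class vanishing on $H$ comes from local invariants or from $H^1$ of the Lie group $G(K_Ak_1/k)$. The duals of the local invariants at $S'$ vanish at $\fP$, since $\fP$ is good. The duals of the other terms are finitely generated over $\Z_l$, so they also vanish at $\fP$. A group is not the union of two proper subgroups. We can therefore choose $h_1,\dots,h_r\in H$, one after the other, such that the $c(h_i)$ and the $c'(h_i)$ are bases of these two spaces.

The only $\Z_l$-extension of $k$ in $k_1$ is the cyclotomic one. So some $\gamma$ in a pro-$l$ subgroup of $G_{k_1}$ has $x_0(\gamma)\neq0$. Let $q_{ji}$ be a sequence of primes whose Frobenius elements converge to $\gamma^{l^j}h_i$. They split in larger and larger layers of $k_1$. By class field theory there is thus an $x_{ji}$ which is surjective on inertia at $q_{ji}$ and unramified elsewhere.

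Pass to the limit of the matrices over $\La_0[[T]]$, first in $m$ and then in $j$. By (4.1), at $T=0$ the limit has the form
$$\begin{pmatrix}\Theta&0\\ c'&0\end{pmatrix},$$
where the rows of $c'$ represent the $c'(h_i)$. Over $\mathbb K$, the first block column is injective and its cokernel is $N\otimes\mathbb K$.

To first order in $T$, the $i$-th of the last $r$ columns is the Bockstein image of the local invariant at $q_{ji}$. This is the image of the class $\sum_{i'}T_{i'}x_{ji'}$ in local $H^1$. The unramified part of that class maps to zero in $N$. By duality its ramified part maps to a unit times $T_i\,c(h_i)$. So modulo $\fP$ the determinant begins with a nonzero multiple of $T_1\cdots T_r$.\qed

{\sc Proof of Proposition 5.} Write $\theta=\theta_{k,S}$ and $\mho=\mho_S(\xi_A)$, and let $\fP$ be good. Normalize the determinant in Lemma {\sc h} so that at $T=0$ it equals $\mho\prod_i(1-[q_{ji}])$. Let $b_j'$ be the coefficient of $T_1\cdots T_r$ in the corresponding series for $\theta$.

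Let $\chi$ be a noncyclotomic character of $A$ of finite order, nontrivial on every decomposition group at $S'$. For large $j$ it is trivial at $\Si_j$, so $s(\chi)=r$. Use Proposition 4 with the variable $T_0$ of $x_0$ and the variables $T_1,\dots,T_r$. The coefficients of $T_0^r$ are $\theta(\chi)$ and $\mho(\chi)$, each multiplied by $\prod_i(-x_0(q_{ji}))\neq0$. Comparing them with the coefficients of $T_1\cdots T_r$ gives
$$\theta(\chi)\,b_j(\chi)=\mho(\chi)\,b_j'(\chi)\,.$$
Pass to the limit in $j$. Such $\chi$ are Zariski dense, so $\theta b=\mho\,b'$ over an unramified extension of $W$. By faithful flatness,
$$b\,\theta\in\mho\cdot\La A\qquad\text{with }b\in\La_0\setminus\fP\,.\eqno(5.1)$$
For minimal $\fP$, (5.1) and (L3) show that $\mho$ is a non-zero-divisor.

If $\fP$ is not good, divide $A$ by the inertia groups at the offending primes and remove these primes from $S$. As $l\notin\fP$, this does not change the localization at $\fP$. It removes the same Euler factors from $\theta$ and $\mho$. So (5.1) holds for every $\fP$ of height one. All associated primes of $\La_0/\mho$ have height one, and $\La A$ is flat over $\La_0$. Hence $\theta=u\,\mho$ with $u\in\La A$.

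It remains to see that $u$ is a unit. Write $A=A_0\times\Z_l^2$ with $A_0$ finite. By (L2), the product of the values of $u$ at the characters of $A_0$ is, up to a unit, the value $u(1)$ for the fixed field of $\Z_l^2$. So it suffices to show, for every $k$, that $u(1)$ is a unit.

Take $\Si$ nondegenerate for the trivial character. Apply the divisibility just proved to $S\cup\Si_m$ and the compositum of $K_A$ with the fields of the $x_{i,m}$. The quotients $u_m$ deflate to $u$ up to units. In the limit, $\theta_\Si(1)=u_\infty\mho_\Si(1)$, where the constant term of $u_\infty$ is a unit times $u(1)$. Now apply Lemma {\sc e}.\qed

For Proposition 6 we need the algebraic counterpart of Proposition 3.

\begin{stmt}{Lemma i}
Let $H$ be a pro-$l$ group, $U\lhd H$ open with cyclic quotient $Q\ne1$, and $U'/U\le Q$ of order $l$. For a square matrix $\Theta$ over $W[[H]]$, let $\Theta_U\in W[[U^\ab]]$ be the determinant of its restriction to $U$. Then $\Theta_U\equiv\ver(\varphi\,\Theta_{U'})\bmod\tr_Q(W[[U^\ab]])$.
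\end{stmt}
\proof We may assume that $H$ is finite and $U$ is abelian. For a unit of the group ring this is the M\"obius--Wall congruence [RW, Proposition 5] for cyclic $Q$. The proof in [RW, \S2] uses only one property of the coefficient ring: it is additively generated by central elements on which the transfer acts as the $l$-th power. For $W_m$ and $\ver\circ\,\varphi$, the Teichm\"uller representatives are such elements.

As $W[H]$ is local, invertible matrices follow. Finally, the congruence is a system of polynomial equations in finitely many Witt coordinates of the entries, and invertibility is a dense open condition.\qed

{\sc Proof of Proposition 6.} Replacing $k$ by the fixed field of $H$, we may assume that $G=H=\langle z\rangle\times P$, with $P$ an $l$-group. The congruence decomposes according to the characters $\chi$ of $\langle z\rangle$; here we use $\varphi\circ\chi=\chi^l$. Fix $\chi$, twist by it, and regard $U$ as a subgroup of $P$.

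Apply Lemma {\sc h} to the image of $G_k$ in $\langle z\rangle\times\Ga$, and to the prime $\fP$ above $l$ belonging to $\chi$. For a suitable $j$ we get a set $\Si=\Si_j$ and characters $x_i$ such that the determinant for $k$ and $\chi$ is nonzero modulo $l$ in the power series ring $R=W^*[[\Ga]][[T]]$.

Repeat the definition of the $u_U$ with $S\cup\Si_m$ in place of $S$, including the characters $x_{i,m}$, and pass to the limit. This gives equations $\theta_U=\tilde u_U\mho_U$ in $R[U^\ab]$, with units $\tilde u_U$. The $\theta_U$ satisfy Proposition 3 and the $\mho_U$ satisfy Lemma {\sc i}. Therefore
$$\big(\tilde u_U-c\ver(\varphi\,\tilde u_{U'})\big)\,\mho_U=0\quad\text{in}\quad\hat H^0(Q,R[U^\ab])\,.$$
This ring is a power series ring over the Artinian local ring $\hat H^0(Q,W^*[U^\ab])$. Modulo the maximal ideal of the latter, $\mho_U$ is a unit times the $|Q|$-th power of the determinant for $k$, and so is nonzero. Hence $\mho_U$ is a non-zero-divisor and can be cancelled.

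Now set all variables equal to zero. Two matrices giving the same complex have determinants differing by that of a unit. So (L1) and (4.1) show that the $\tilde u_U$ specialize to the $u_U$ times the restrictions of one unit of $W[P]$. These restrictions satisfy Lemma {\sc i}, and (ii) follows.\qed

\Section{6}{Proof of Theorem 7}

Conditions (i) and (ii) are inherited by subquotients $H$ of $\tilde P$. By Lemma {\sc i} they are preserved when $u$ is multiplied by an element of $\Det W[H]^\times$.

Let $T(H)$ be the free $W$-module on the conjugacy classes of $H$. By (i), $u$ is Galois equivariant over $W$. So there is a unique element $\log u\in T(H)[1/l]$ with $\rho(\log u)=\log u(\rho)$ for all characters $\rho$. Put
$$\Phi\Big(\sum w_hh\Big)=\sum\varphi(w_h)h^l\,,\qquad\LL u=(1-\Phi/l)\log u\,.$$
By the theorem of Oliver and Taylor, $\LL(\Det x)\in T(H)$ for $x\in W[H]^\times$; see [Ol, Chapter 6] and [IV]. The first two claims follow the method of [RW, \S4].

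{\sc Claim 1\,:} {\em Let $z\in[H,H]$ be central of order $l$. If $u$ is trivial on $R(H/\langle z\rangle)$ and $\log u\in T(H)$, then $u\in\Det W[H]^\times$.}

The element $\log u$ lies in $(z-1)T(H)$. In the commutative ring $W[\langle z,h\rangle]$ we have $(z-1)^l\in l(z-1)W[\langle z\rangle]$, and
$$\log(1+(z-1)y)\equiv(z-1)(y-y^l)\mod(z-1)^2.$$
The residue field is algebraically closed. So Hensel's lemma shows that each $(z-1)wh$, $w\in W$, is the logarithm of an element of $1+(z-1)W[H]$. Dividing $u$ by a determinant, we may thus assume that $\log u=0$.

For $U\ni z$, the unit $u_U\in1+(z-1)W[U^\ab]$ then has finite order. By Higman's theorem [Ol, Theorem 7.3] it is a power of $z$. Also $u_H=1$, because $z\in[H,H]$. Suppose that $U$ has index $l$ in $U'$ and that $u_{U'}=1$. Then (ii) gives $u_U\equiv c$, and the augmentation shows that $c\equiv1\bmod l$. So $u_U-1$ is a trace. In a trace, every fixed group element has coefficient divisible by $l$. Hence $u_U=1$.

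By induction $u_U=1$ for all $U\ni z$. Every irreducible character of $H$ is induced from a linear character of such a $U$. So $u=1$.

{\sc Claim 2\,:} {\em If $H$ has an abelian normal subgroup $A$ with cyclic quotient, then $u\in\Det W[H]^\times$.}

We use induction on $|H|$; the abelian case is (i). Otherwise choose $z$ as in Claim 1, and assume, as we may, that $u$ is trivial on $R(H/\langle z\rangle)$. Let $h\in H$, and put $U=\langle h\rangle A$ and $Q=H/U$.

The $U$-conjugacy classes in $hA$ are the fibres of $U\to U^\ab$. Hence the coefficient of $\log u_U$ at the image $\bar h$ of $h$ is $|{\rm stab}_Q(\bar h)|$ times the coefficient of $\log u$ at $h$. By Claim 1 it is therefore enough to show that $\log u_U\in\tr_Q(W[U^\ab])$.

If $Q=1$, then $u_U=1$. Otherwise $\ver(z)=1$ gives $\ver(\varphi u_{U'})=1$. The augmentation then shows that $c\equiv1\bmod|Q|$, so $u_U-1$ is a trace. It also lies in $(z-1)W[U^\ab]$. The quotient by this ideal is a permutation module, which has $\hat H^{-1}=0$. So $u_U-1=(z-1)\tr_Q(y)$ for some $y$. The traces form an ideal among the invariants, and $(z-1)^i/i\in W[\langle z\rangle]$ for all $i\ge1$. The logarithm series thus shows that $\log u_U$ is a trace.

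{\sc Claim 3\,:} {\em The image of $\LL u$ in $T(P)[1/l]$ is integral.}

For $H\le\tilde P$ and $g\in\tilde P$ put
$$\Res_i(wg)=\sum\varphi^i(w)\,x^{-1}g^{l^i}x\,,$$
the sum running over the $\langle g\rangle$-orbits $\langle g\rangle xH$ of length $l^i$ on $\tilde P/H$. The sum $\Res=\sum_i\Res_i$ is the modified restriction of [RW]. We have $\log(u|_H)=\Res_0\log u$. Counting the orbits of $g^l$ gives
$$\Res_0\Phi=\Phi\Res_0+l\Res_1\,,\qquad\Res_i\Phi=l\Res_{i+1}\quad(i\ge1)\,.$$
It follows that $\LL(u|_H)=\Res\LL u$.

Let $g\in\tilde P$ have image $\bar g\neq1$ in $P$. The image of its centralizer in $P$ is cyclic. Otherwise, as $l$ is odd, that image would contain a group of type $(l,l)$ generated by a power of $\bar g$ and one more element, and these two have commuting lifts. Let $H$ be the preimage in $\tilde P$ of this cyclic group. By Claim 2, $\LL(u|_H)$ is integral.

As $H$ contains the centralizer of $g$, the coefficient of $\LL(u|_H)$ at $g$ is the coefficient of $\LL u$ at $g$ plus terms from the $\Res_i$ with $i\ge1$. These terms are integer multiples of Frobenius conjugates of coefficients at elements whose image in $P$ has larger order than $\bar g$. By descending induction on that order, all coefficients of $\LL u$ at elements with $\bar g\neq1$ are integral. The sum of all coefficients is $(1-\varphi/l)\log u(1)\in W$. So the coefficient at $1\in P$ is integral as well.

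We can now show, by induction, that $u\in\Det W[H]^\times$ for every quotient $H$ of $P$. If $H$ is not abelian, choose $z$ as before and arrange that $u$ is trivial on $R(H/\langle z\rangle)$. Since $\Phi$ kills $(z-1)T(H)$, we have $\log u=\LL u$. This is integral by Claim 3, and Claim 1 applies.\qed

\Section{7}{Proof of the Theorem}

Choose a matrix $\Theta_0$, of size $t\ge3$, giving $D_S(\Z_l[[G\times\Ga]])$. For each finite quotient $\bar G$ of $G$ it defines a function $u$ on $R\bar G$, as in the introduction, and these functions are compatible.

{\sc Claim\,:} $u\in\Det W[\bar G]^\times$.

First let $H=\langle z\rangle\times P$ be an $l$-elementary subgroup of $\bar G$, with fixed field $k'$. Let $M/k'$ be the extension with group $P$. Let $B\le P$ be of type $(l,l)$, with fixed field $k_B$. By a theorem of Tate, $H^2(G_{k_B},\Q_l/\Z_l)=0$ [Se, \S6]. Hence the nontrivial class in $H^2(B,\Q_l/\Z_l)$ is the transgression of a character of $G_M$. In the resulting central extension of $B$, lifts of two generators do not commute.

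Let $\tilde M$ be the compositum of the fields of all these characters and their conjugates over $k'$. Then $\tilde P=G(\tilde M/k')\to P$ is as in Theorem 7. Enlarge $S$ and apply Proposition 6 to $\langle z\rangle\times\tilde P$. By (L1) and (4.1), the new function agrees with $u$ on $RH$ up to an element of $\Det W[H]^\times$. Theorem 7, applied for each character of $\langle z\rangle$, now gives $u|_H\in\Det W[H]^\times$.

The passage to $\bar G$ is a standard induction argument. The kernel of the decomposition map of $\bar G$ is generated by the $\ind(\chi-\chi')$ with $\chi,\chi'$ congruent linear characters [De, 1.8]. By (i), the reduction of $u$ modulo the maximal ideal therefore factors through the decomposition map. Dividing by a determinant, we may assume that $u$ takes values in the principal units.

All roots of unity of order prime to $l$ lie in $W$. So the Witt--Berman theorem gives a relation $m\cdot1=\sum\ind_{H_i}^{\bar G}\alpha_i$, with $l\nmid m$, with $l$-elementary $H_i$, and with virtual characters $\alpha_i$ realized on $W$-lattices. Thus $u^m\in\Det W[\bar G]^\times$. Being principal-unit valued, $u^m$ lies in $\Det(1+{\rm rad}\,W[\bar G])$, which is a $\Z_l$-module. The Claim follows.

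Write $G=\varprojlim G_i$, and choose $x_i\in GL_t(W[G_i])$ with $\Det x_i=u$. We have $SK_1(W[G_i])=1$ by [IV]. So $x_i$ differs from the image of $x_{i+1}$ by a product of elementary matrices. Such a product lifts, and we can make the $x_i$ compatible. Let $x\in GL_t(\La G)$ be their limit, and let $\Theta$ be $x$ times the image of $\Theta_0$ under $\Ga\to1$.

Then $\Theta$ gives the same complex as that image. By the definition of $u$,
$$\Det\Theta(\ind_{k'}^k\chi)=\theta_{k',S}(\chi)$$
for all characters $\chi$ of $G(K/k')$ of finite order. Both sides are given by elements of $W[[G(K/k')^\ab]]$. These elements are therefore equal, and the formula holds for all continuous characters.\qed

\bigskip\bigskip{\sc References}
\small
\begin{description}\itemsep0pt
\item[{\rm[BBDS]}] Bullach, D., Burns, D., Daoud, A.\ and Seo, S., {\em Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems.} arXiv:2111.14689
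\item[{\rm[Bo]}] Bouganis, Th., {\em Non-abelian congruences between special values of $L$-functions of elliptic curves; the CM case.} arXiv:1006.1108
\item[{\rm[BV]}] Bouganis, Th.\ and Venjakob, O., {\em On the non-commutative main conjecture for elliptic curves with complex multiplication.} Asian J.\ Math.\ {\bf 14} (2010)
\item[{\rm[CFKSV]}] Coates, J., Fukaya, T., Kato, K., Sujatha, R.\ and Venjakob, O., {\em The $GL_2$ main conjecture for elliptic curves without complex multiplication.} Publ.\ Math.\ IH\'ES {\bf 101} (2005)
\item[{\rm[Co]}] Colmez, P., {\em R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques.} Invent.\ Math.\ {\bf 91} (1988)
\item[{\rm[CS]}] Colmez, P.\ and Schneps, L., {\em $p$-adic interpolation of special values of Hecke $L$-functions.} Compositio Math.\ {\bf 82} (1992)
\item[{\rm[De]}] Deligne, P., {\em Les constantes des \'equations fonctionnelles des fonctions $L$.} Springer Lecture Notes in Math.\ {\bf 349} (1973)
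\item[{\rm[DS]}] Dasgupta, S.\ and Spie\ss, M., {\em The Eisenstein cocycle, partial zeta values and Gross--Stark units.} arXiv:1411.4025
\item[{\rm[dS]}] de Shalit, E., {\em Iwasawa Theory of Elliptic Curves with Complex Multiplication.} Academic Press (1987)
\item[{\rm[FK]}] Fukaya, T.\ and Kato, K., {\em A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory.} AMS Translations, Series 2, {\bf 219} (2006)
\item[{\rm[Gi]}] Gillard, R., {\em Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes.} J.\ reine angew.\ Math.\ {\bf 358} (1985)
\item[{\rm[HO]}] Hara, T.\ and Ochiai, T., {\em On the $p$-adic $L$-function and Iwasawa Main Conjecture for an Artin motive over a CM field.} arXiv:2407.06983
\item[{\rm[Hs]}] Hsieh, M.-L., {\em Eisenstein congruence on unitary groups and Iwasawa main conjectures for CM fields.} J.\ Amer.\ Math.\ Soc.\ {\bf 27} (2014)
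\item[{\rm[IV]}] Izychev, D.\ and Venjakob, O., {\em Galois invariants of $K_1$-groups of Iwasawa algebras.} arXiv:1006.5357
\item[{\rm[JK]}] Johnson-Leung, J.\ and Kings, G., {\em On the equivariant main conjecture for imaginary quadratic fields.} J.\ reine angew.\ Math.\ {\bf 653} (2011)
\item[{\rm[Kk]}] Kakde, M., {\em The main conjecture of Iwasawa theory for totally real fields.} Invent.\ Math.\ {\bf 193} (2013)
\item[{\rm[KS]}] Kings, G.\ and Sprang, J., {\em Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation.} arXiv:1912.03657
\item[{\rm[MR]}] Mazur, B.\ and Rubin, K., {\em Kolyvagin systems.} Memoirs of the AMS {\bf 168/799} (2004)
\item[{\rm[Ol]}] Oliver, R., {\em Whitehead Groups of Finite Groups.} LMS Lecture Notes {\bf 132} (1988)
\item[{\rm[OV]}] Oukhaba, H.\ and Vigui\'e, S., {\em On the $\mu$-invariant of Katz $p$-adic $L$-functions attached to imaginary quadratic fields.} Forum Math.\ {\bf 28} (2016)
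\item[{\rm[Ru]}] Rubin, K., {\em The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields.} Invent.\ Math.\ {\bf 103} (1991)
\item[{\rm[RW]}] Ritter, J.\ and Weiss, A., {\em On the `main conjecture' of equivariant Iwasawa theory.} J.\ Amer.\ Math.\ Soc.\ {\bf 24} (2011); cited in the numbering of the arXiv version of 2010
\item[{\rm[Se]}] Serre, J.-P., {\em Modular forms of weight one and Galois representations.} In: Algebraic Number Fields (ed.\ A.\ Fr\"ohlich), Academic Press (1977)
\item[{\rm[Sw]}] Sweeting, N., {\em Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory.} arXiv:2012.11771
\item[{\rm[Vi]}] Vigui\'e, S., {\em On the classical main conjecture for imaginary quadratic fields.} arXiv:1103.1125
\end{description}
\end{document}
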